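\documentclass[12pt,a4paper]{amsart}

\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\Gs}{\mathcal G_s}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\ord}{ord}

\usepackage{hyperref}

\title{Arithmetic Gevrey series at almost all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
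We consider the $v$-adic values at algebraic points of holonomic arithmetic Gevrey series of positive order, a class which contains Euler's series $\sum_{n=0}^\infty n!t^n$ and all holonomic $F$-series. At a non-zero ordinary point of the differential system, an algebraic relation between such values either is the specialisation of a relation between the series, or holds only above a set of primes with convergent sum of reciprocals. In particular, a theorem which Andr\'e obtained under a conjecture on $G$-functions holds unconditionally, and its hypothesis is needed only on a set of primes of positive density. We also prove a result of this kind outside the arithmetic Gevrey class, for the generalised factorial series $\sum_{n=0}^\infty \theta(\theta+1)\cdots(\theta+n-1)t^n$ with an algebraic parameter $\theta$ of any degree.
\end{abstract}

\maketitle

\section{Introduction}

At an integer point, Euler's divergent series
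\begin{equation}\label{euler}
F(t)=\sum_{n=0}^\infty n!t^n
\end{equation}
and its derivatives have a sum in every field $\Q_p$. Certain relations between these sums are true for all $p$. For instance, $\sum_{n=0}^\infty n\cdot n!=-1$ results from putting $t=1$ in the identity $t^2F'=(1-t)F-1$. One expects every algebraic relation between values of such series to have a functional explanation of this kind. At an individual prime this is wide open: no $p$ is known for which $\sum n!$ is irrational in $\Q_p$ (see \cite{EMS2023}). The literature therefore fixes a relation and asks for how many primes it can hold.

V.~G.~Chirski\u\i\ \cite{Chirskii1990} adapted the Siegel--Shidlovskii method to his class of $F$-series and ruled out non-trivial global relations\footnote{A relation between the values of power series over a number field is \emph{global} if it is true in each completion in which all the series involved converge.} between them. Bertrand, Chirski\u\i, and Yebbou \cite{BCY} made this effective. Starting with Matala-aho and Zudilin \cite{MZ}, several authors have excluded relations on proper subsets of the primes \cite{EMS2019}, \cite{Palojarvi}, \cite{Seppala}, but these subsets have to be large. Thus L.~Sepp\"al\"a \cite{Seppala} showed that a non-zero linear form in $1,F(\alpha_1),\ldots,F(\alpha_m)$ cannot vanish at all the valuations above the primes in more than $\frac{m}{m+1}\varphi(n)$ reduced classes modulo $n$.

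Y.~Andr\'e \cite{Andre1}, \cite{Andre2} placed the question in the wider class of arithmetic Gevrey series of order $s>0$. His \cite[Th\'eor\`eme 3.2.1]{Andre2} says that if such a series vanishes at a point $\alpha\ne0$ for all but finitely many valuations, then $\alpha$ is an apparent singularity of its minimal differential equation. That theorem is conditional on a conjectural characterisation of $G$-functions \cite[Conjecture 3.1.3]{Andre2}. For $E$-functions, Andr\'e's theory led to the lifting theorem of Beukers \cite{Beukers}; see \cite{AF} for a recent treatment.

In this paper we prove a lifting theorem for the whole of Andr\'e's class, and we need the relation to hold only on a thin set of primes. Any set of positive density is enough, and so is any set with divergent sum of reciprocals (Theorem \ref{lifting}). Andr\'e's theorem follows under the same weak hypothesis and without the conjecture (Theorem \ref{division}). Both rest on Theorem \ref{linear}, which bounds a linear form from below at almost all primes.

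The generalised factorial series of \cite{Seppala} is, after scaling the variable,
\begin{equation}\label{gen}
G(\theta,t)=\sum_{n=0}^\infty(\theta)_nt^n,\qquad (\theta)_n=\theta(\theta+1)\cdots(\theta+n-1).
\end{equation}
For an irrational algebraic $\theta$ it lies outside Andr\'e's class, and it converges only for a part of the valuations. Chirski\u\i\ \cite{Chirskii2014} obtained non-vanishing at infinitely many primes for certain hypergeometric series with irrational parameters. In Theorem \ref{parameter} we show that \eqref{gen} avoids any given algebraic value at almost all primes, whatever the degree of $\theta$.

All our statements concern a given relation and varying primes. They do not settle the irrationality of a value at a fixed prime. The results and a sketch of the method are in Section \ref{sec:results}, and Section \ref{sec:examples} has some examples.

\section{Preliminaries: Valuations and arithmetic Gevrey series}

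\subsection{Valuations and heights}

Throughout, $\K\subset\C$ is a number field of degree $\kappa$ with ring of integers $\Z_\K$. For $v|p$ we normalise $|p|_v=1/p$ and $\ord_vp=1$. With the local degrees $\kappa_v$ and $\|\cdot\|_v=|\cdot|_v^{\kappa_v/\kappa}$, the product formula reads $\prod_v\|x\|_v=1$ for $x\neq0$. The absolute value of a vector is the maximum over its coordinates, and
$$
h(\overline\xi)=\sum_v\log\|\overline\xi\|_v\ge0
$$
is the height of a non-zero vector. If $f\in\K[[t]]$ converges in $\K_v$ at $\alpha\in\K$, its sum is written $f_v(\alpha)$. Any condition on $f_v(\alpha)$ includes the requirement that this sum exists.

\subsection{Sparse sets of primes}

For a set $S$ of primes, put
$$
w(S,x)=\sum_{p\in S,\ p\le x}\frac{\log p}{p}.
$$
For the set of all primes this is $\log x+O(1)$. We call $S$ \emph{sparse} if $w(S,x)=O((\log x)^{1-\delta})$ for some $\delta>0$. A finite union of sparse sets is sparse. By partial summation, a sparse set satisfies $\sum_{p\in S}1/p<\infty$.

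\subsection{Arithmetic Gevrey series}

A series is \emph{holonomic} if it satisfies a non-trivial linear differential equation over $\K(t)$. A \emph{$G$-function} is a holonomic series $\sum a_nt^n\in\K[[t]]$ such that the conjugates of $a_n$ and the common denominator of $a_0,\ldots,a_n$ are bounded by $c^{n+1}$ for some $c$. Fix a rational number $s>0$, put $\gamma_n=\lfloor sn\rfloor!$, and let
$$
\Gs=\left\{\sum_{n=0}^\infty\gamma_na_nt^n\ \middle|\ \sum_{n=0}^\infty a_nt^n\text{ is a $G$-function}\right\}.
$$
These are the holonomic arithmetic Gevrey series of order $s$ over $\K$. They form a $\K[t]$-algebra closed under differentiation \cite{Andre1}, and $\mathcal G_1$ contains the holonomic $F$-series. We use the following known, unconditional facts.

\begin{itemize}
\item[(A1)] (Chudnovsky, Katz, Andr\'e; see \cite[Section 3]{Andre1} and \cite{DGS}.) The minimal operator of a non-zero $G$-function is a $G$-operator, and a product of $G$-operators is a $G$-operator. A $G$-operator is Fuchsian with rational exponents, and all its solutions in $\K[[t]]$ are $G$-functions.
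\item[(A2)] (Andr\'e \cite{Andre1}; see also \cite[Section 2.1]{Andre2}.) If $f\in\Gs\setminus\{0\}$ and $\alpha\in\K\setminus\{0\}$, then the minimal operator of $f$ has a basis of solutions in $\K[[t-\alpha]]$.
\end{itemize}

\section{Results}\label{sec:results}

Fix $\alpha\in\K\setminus\{0\}$. We say that a column vector $\overline f$ of series is \emph{regular at $\alpha$} if it satisfies a system $\overline f\,'=A\overline f$, where the entries of $A$ lie in $\K(t)$ and have no pole at $\alpha$.

\begin{theorem}\label{linear}
Let $f_0=1,f_1,\ldots,f_m\in\Gs$, $m\ge1$, be linearly independent over $\K(t)$ and form a vector regular at $\alpha$. There is a constant $c$ with the following property. Let $N\in\Z_{\ge2}$, and let $\lambda_0,\ldots,\lambda_m\in\Z_\K$ be not all zero, with all their conjugates of modulus at most $e^N$. Write
$$
\Lambda_v=\lambda_0+\lambda_1f_{1,v}(\alpha)+\ldots+\lambda_mf_{m,v}(\alpha).
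$$
If $S$ is the set of primes $p\le N$ such that $|\Lambda_v|_v\le p^{-N/p}$ for some $v|p$, then
$$
w(S,N)\le c\,(\log N)^{1-\frac1{m+2}}.
$$
\end{theorem}

\begin{remark}
For fixed $\lambda_i$, the primes with $\Lambda_v=0$ for some $v|p$ thus form a sparse set. So do those with $|\Lambda_v|_v\le p^{-p^\varepsilon}$, for any $\varepsilon>0$. Indeed, $p^\varepsilon\ge N/p$ for $N^{1/(1+\varepsilon)}\le p\le N$, and the bounds for consecutive ranges of this form add up like a geometric series.
\end{remark}

\begin{theorem}\label{lifting}
Let $f_1,\ldots,f_m\in\Gs$ form a vector regular at $\alpha$, and let $Q\in\K[X_1,\ldots,X_m]$. Suppose that the set of primes $p$ such that
\begin{equation}\label{relation}
Q(f_{1,v}(\alpha),\ldots,f_{m,v}(\alpha))=0
\end{equation}
for some $v|p$ is not sparse. Then there is a polynomial $\widetilde Q\in\K[t,X_1,\ldots,X_m]$ with
$$
\widetilde Q(t,f_1(t),\ldots,f_m(t))=0,\qquad \widetilde Q(\alpha,X_1,\ldots,X_m)=Q(X_1,\ldots,X_m).
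$$
In the variables $X_i$ it has the same degree as $Q$, and it is homogeneous if $Q$ is. Consequently \eqref{relation} holds for every non-Archimedean $v$ at which the series converge.
\end{theorem}

The next theorem has no regularity assumption. It contains \cite[Th\'eor\`eme 3.2.1]{Andre2}.

\begin{theorem}\label{division}
For $f\in\Gs\setminus\{0\}$ the following are equivalent.
\begin{itemize}
\item[(i)] The set of primes $p$ such that $f_v(\alpha)=0$ for some $v|p$ is not sparse.
\item[(ii)] The series $f(t)/(t-\alpha)$ belongs to $\Gs$.
\item[(iii)] The minimal operator of $f$ has a basis of solutions in $(t-\alpha)\K[[t-\alpha]]$.
\item[(iv)] We have $f_v(\alpha)=0$ for every non-Archimedean $v$ at which the series converges.
\end{itemize}
\end{theorem}

\begin{theorem}\label{parameter}
Let $\theta\in\K\setminus\Z_{\le0}$ and $\beta\in\K$. The set $S$ of primes $p$ such that
$$
\sum_{n=0}^\infty(\theta)_n\alpha^n=\beta\quad\text{in }\K_v
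$$
for some $v|p$ satisfies $w(S,x)=O\left((\log x)^{8/9}\right)$.
\end{theorem}

Here is the plan for Theorem \ref{linear}. We regard the coefficients of the linear form as variables $y_0,\ldots,y_m$ and look for polynomials $P(t,\overline y)$, homogeneous of a large degree $M$ in $\overline y$, which vanish modulo $t^N$ on the hyperplane
$$
y_0+y_1f_1(t)+\ldots+y_mf_m(t)=0.
$$
Auxiliary variables of this kind also occur in the graded Pad\'e approximations of Chudnovsky \cite{Chudnovsky}. If $\Lambda_v$ is small, then so is $W=P(\alpha,\overline\lambda)$, and the primes of $S$ contribute about $-Nw(S,N)$ to the logarithm of the product formula. The degree of $P$ in $t$ can be kept near $N/M$. Its coefficients then contribute only about $(N/M)\log N$, since the factorials can be scaled out of the linear equations which define $P$.

It remains to have $W\ne0$ for a polynomial of small height. We first find a $P$ with $W\neq0$ and no control of the height. Its multiples show that the value and about $N/M$ derivatives at $(\alpha,\overline\lambda)$ are independent linear forms on the space of all $P$. By the theorem of Bombieri and Vaaler, so many independent forms cannot all vanish on the vectors of small height.

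Two more ingredients are needed. The definition of $\Gs$ bounds the denominators only on average over $p$, so it does not control the tail of a series at a given prime; Lemma \ref{denominators} supplies this control. For an irrational $\theta$, the factorials cannot be scaled out of the equations. We then make $\theta$ a variable too, impose the equations at its integer values, and use the shift $\theta\mapsto\theta-1$ to produce enough linear forms.

\section{Denominators}

\begin{lemma}\label{denominators}
Let $g=\sum a_nt^n$ be a $G$-function. For every integer $T\ge2$ there is a positive integer $\Delta_T$, with $\log\Delta_T=O(T)$, such that
\begin{equation}\label{denbound}
\ord_va_n\ge-\left(1+\frac nT\right)\ord_p\Delta_T
\end{equation}
for all $n\ge0$, all $p\le T$ and all $v|p$.
\end{lemma}

\begin{proof}
We may assume that $g$ is not a polynomial. Write its minimal operator, of order $r$, as $\mathcal L=\sum_{i=0}^kt^iB_i(t\frac{d}{dt})$ with $B_i\in\Z_\K[x]$ and $B_0B_k\ne0$. Then $k\geq1$ and $\deg B_i\le r$. By (A1), both $B_0$ and $B_k$ have degree $r$ and rational roots. The coefficients of $g$ satisfy the recurrence $\sum_iB_i(n+k-i)u_{n+k-i}=0$. For $\overline u_n=(u_n,\ldots,u_{n+k-1})^T$ it takes the form
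$$
b(n)\overline u_{n+1}=B(n)\overline u_n,\qquad b(x)=B_0(x+k),
$$
where $B(x)$ is a matrix of polynomials of degree at most $r$ and $\det(B/b)=\pm B_k/b$. Fix an integer $n_0\ge0$ exceeding the roots of $b$ and $B_k$. Let $\Phi(n)$, $n\ge n_0$, be the matrix solution with $\Phi(n_0)=I$.

For any solution $(u_n)_{n\ge n_0}$ in $\K$, the operator $\mathcal L$ maps $\sum_{n\ge n_0}u_nt^n$ to a polynomial. This series is therefore annihilated by some $(\frac d{dt})^i\mathcal L$, and it is a $G$-function by (A1). So the matrices $\Phi(n)$, $n\le X$, have a common denominator of size $e^{O(X)}$. The same is true of their inverses. Indeed, $1/\det\Phi(n_0+n)$ is the $n$th power of a constant times a product of $r$ quotients $(\rho)_n/(\rho')_n$ with $\rho,\rho'\in\Q_{>0}$, and such quotients have common denominators of exponential growth \cite[Chapter II]{Siegel}.

Put $B^{[l]}(x)=B(x+l-1)\cdots B(x)$, and define $b^{[l]}$ likewise. Then
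$$
B^{[l]}(n)=b^{[l]}(n)\,\Phi(n+l)\Phi(n)^{-1}\qquad(n\ge n_0).
$$
Since $b$ has rational roots, there is a fixed integer $d\ge1$ such that $d^{\,l}b^{[l]}(n)/l!^r\in\Z_\K$ for all $l$ and $n$. Hence there is a positive integer $\Delta=e^{O(T)}$ such that
\begin{equation}\label{block}
\Delta\,B^{[l]}(n)/l!^r\quad\text{has entries in }\Z_\K\qquad(0\le l\le T)
\end{equation}
for $n_0\le n\le n_0+rT$. The entries are polynomials in $n$ of degree at most $rT$. By Newton's interpolation formula, \eqref{block} holds for \emph{all} integers $n$.

Now let $n=jT+l$ with $0\le l<T$, and let $v|p$, $p\le T$. Split $B^{[n]}(n_0)$ into $j+1$ blocks. From \eqref{block} and $\ord_pl!\ge\frac l{p-1}-\log_p(l+1)$ we get
$$
\ord_vB^{[n]}(n_0)\ge\frac{rn}{p-1}-(j+1)\left(\ord_p\Delta+r\log_p(T+1)\right).
$$
Let $d'$ be a positive integer divisible by the leading coefficient of $b$. Counting the multiples of $p,p^2,\ldots$ in an arithmetic progression gives
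$$
\ord_vb^{[n]}(n_0)\le\frac{rn}{p-1}+n\ord_pd'+O(\log_p(n+2)).
$$
Moreover $\log_p(n+2)=O((j+1)\log_pT)$ and $\log_pT\le2\ord_p\lcm(1,\ldots,T)$. Since $\overline a_{n_0+n}=B^{[n]}(n_0)\overline a_{n_0}/b^{[n]}(n_0)$, inequality \eqref{denbound} holds with
$$
\Delta_T=d''\,\Delta\,d'^{\,T}\lcm(1,\ldots,T)^{c},
$$
where $d''$ is a common denominator of $a_0,\ldots,a_{n_0+k-1}$ and $c$ is a large fixed integer.
\end{proof}

\begin{corollary}\label{convergence}
Let $f\in\Gs$, and let $S$ be the set of primes $p$ such that, for some $v|p$, the coefficients of $f$ do not tend to zero in $\K_v$. Then $w(S,x)=O(1)$.
\end{corollary}

\begin{proof}
We have $\ord_p\gamma_n\ge sn/p-1$. By \eqref{denbound}, each $p\in S$ with $p\le T$ therefore satisfies $\ord_p\Delta_T\ge sT/p$. Hence $w(S,T)\le(\log\Delta_T)/(sT)$.
\end{proof}

\begin{corollary}\label{regular}
If $f_1,\ldots,f_m\in\Gs$, then $\K(t)$ is algebraically closed in $\F=\K(t,f_1,\ldots,f_m)$.
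\end{corollary}

\begin{proof}
It suffices to consider an element $g\in\F$ integral over $\K[t]$, with monic minimal polynomial $Q\in\K[t][Y]$. As $\K$ is algebraically closed in $\K((t))$, the polynomial $Q$ is absolutely irreducible. It therefore stays irreducible modulo all but finitely many $v$. By Corollary \ref{convergence} we can choose such a $v$ for which $g=g_1/g_2$, where the coefficients of $g_1,g_2\in\K_v[[t]]$ tend to zero. Scale $g_2$ to have Gauss norm $1$. Then $g_1$ has Gauss norm at most $1$, because $Q$ is monic. The reductions of $g_1$ and $g_2$ are polynomials, and their quotient is a root of the reduction of $Q$. Thus $\deg_YQ=1$.
\end{proof}

\section{Linear forms and product formula}

We need the following form of the theorem of Bombieri and Vaaler (\cite{BV}; see \cite[Section 2.9]{BG}). A subspace of $\K^D$ defined by $R$ linear equations, whose non-zero coefficient vectors have height at most $h_1\geq0$, has a basis $(\overline\xi_l)$ with
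\begin{equation}\label{BV}
\sum_lh(\overline\xi_l)\le R\left(h_1+\tfrac12\log D\right)+O_\K(D).
\end{equation}

\begin{lemma}\label{principle}
Let $\mathcal K\subseteq\K^D$ be such a subspace. Let $\phi_1,\ldots,\phi_k$ be linear forms on $\K^D$ whose restrictions to $\mathcal K$ are linearly independent. Suppose that their coefficients lie in $\Z_\K$ and have conjugates of modulus at most $e^{h_2}$. Let $U$ be a finite set of non-Archimedean valuations, and let $\eta_v\ge0$ be such that
$$
|\phi_j(\overline\xi)|_v\le e^{-\eta_v}|\overline\xi|_v\qquad(\overline\xi\in\mathcal K,\ v\in U,\ 1\le j\le k).
$$
Then
$$
\sum_{v\in U}\eta_v\ll_\K h_2+\log D+\frac{R(h_1+\log D)+D}{k}.
$$
\end{lemma}

\begin{proof}
The matrix $(\phi_j(\overline\xi_l))$ has rank $k$, so at least $k$ of the basis vectors are not annihilated by all the $\phi_j$. Among these, let $\overline\xi$ have the least height. Then $kh(\overline\xi)$ is at most the right side of \eqref{BV}. Choose $j$ with $W=\phi_j(\overline\xi)\ne0$. At every non-Archimedean $v$ we have $|W|_v\le|\overline\xi|_v$, so
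\[
0=\sum_v\log\|W\|_v\le h(\overline\xi)+h_2+\log D-\frac1\kappa\sum_{v\in U}\eta_v.\qedhere
\]
\end{proof}

\section{Pad\'e approximations}\label{sec:pade}

In this section and the next, $\overline f=(f_0,\ldots,f_m)^T$ is as in Theorem \ref{linear}, and constants depend only on $\K$, $s$, $\overline f$ and $\alpha$. Write the system as $q\overline f\,'=A\overline f$, where $q$ and the entries $A_{ij}$ lie in $\Z_\K[t]$ and $q(\alpha)\ne0$. After multiplying by $t$ we may assume $q(0)=0$. Put
$$
\ell=\sum_{i=0}^my_if_i(t),\qquad \D=q\frac{\partial}{\partial t}-\sum_{i,j}y_iA_{ij}\frac{\partial}{\partial y_j}.
$$
Then $\D\ell=0$, and $\D$ raises degrees in $t$ by at most a constant $b\geq0$.

A subscript $M\geq1$ will indicate forms of degree $M$ in $\overline y=(y_0,\ldots,y_m)$. For such a form $P$ let
$$
\pi(P)=P\Big(t,-\sum_{i=1}^my_if_i(t),y_1,\ldots,y_m\Big).
$$
Over any extension of $\F=\K(t,f_1,\ldots,f_m)$, this is a linear map from a space of dimension $\mu=\binom{M+m}m$ onto one of dimension $\mu'=\binom{M+m-1}{m-1}$. Its kernel consists of the multiples of $\ell$. Our approximations are the elements of the $\K[t]$-module
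$$
I_N=\left\{P\in\K[t][\overline y]_M\ \middle|\ \pi(P)\equiv0\bmod t^N\right\}.
$$
The condition says that $P$ lies in the ideal $(\ell,t^N)$ of $\K[[t]][\overline y]$. Hence $\D I_N\subseteq I_N$.

\begin{proposition}\label{generation}
The module $I_N$ has a basis whose elements have degree at most $mN/M+O(M\mu)$ in $t$.
\end{proposition}

In the two lemmas below, $\mathcal W$ is a subspace of $\K(t)[\overline y]_M$ of dimension $j$, and $j'$ is the dimension of the $\F$-span of $\pi(\mathcal W)$.

\subsection{Hyperplane sections}

The first lemma is a weak form of Green's hyperplane restriction theorem \cite{Green}, in the generality given to it by Caviglia \cite{Caviglia}. We give a direct proof.

\begin{lemma}\label{hyperplane}
We have $\mu'-j'\le\frac m{M+m}(\mu-j)$.
\end{lemma}

\begin{proof}
By Corollary \ref{regular}, the tensor product over $\K(t)$ of $M+m$ copies of $\F$ is a domain. Let $\Omega$ be its field of fractions, and let $\ell_1,\ldots,\ell_{M+m}\in\Omega[\overline y]_1$ be the copies of $\ell$. Any $m+1$ of them are linearly independent, since their determinant is the antisymmetrisation of $f_0\otimes\cdots\otimes f_m$, which is non-zero. By induction on $r\le M$, the products of $r$ forms $\ell_i$ with distinct indices span $\Omega[\overline y]_r$: a product of $r-1$ forms leaves at least $m+1$ forms unused.

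Choose $\mu-j$ such products of degree $M$ which form a basis modulo $\Omega\mathcal W$. Some $\ell_i$ occurs in at least $\frac M{M+m}(\mu-j)$ of them. The codimension of $\Omega\mathcal W+\ell_i\Omega[\overline y]_{M-1}$ is then at most $\frac m{M+m}(\mu-j)$. Using the $i$th embedding of $\F$ in $\Omega$, we see that this codimension is $\mu'-j'$.
\end{proof}

\subsection{Determinant}

The next lemma uses the formal exponents of the system, as in the zero estimates of Bertrand and Beukers \cite{BB}.

\begin{lemma}\label{determinant}
If $\D\mathcal W\subseteq\mathcal W$ and $P_1,\ldots,P_j\in I_N$ is a basis of $\mathcal W$, then
$$
\deg_tP_1+\ldots+\deg_tP_j\ge j'N-O(M\mu).
$$
\end{lemma}

\begin{proof}
Let $\LL=\C((u))$ with $u^e=t$, and $\nabla=(et/q)\D$. On $\LL$ this operator is $u\frac d{du}$. By the Hukuhara--Turrittin--Levelt theorem \cite[Chapter 3]{PS}, for a suitable integer $e\geq1$ the space $\LL[\overline y]_1$ has a basis $z_0,\ldots,z_m$ in which the matrix of $\nabla$ is in Jordan form, with diagonal entries $\rho_i\in\C[1/u]$. To a monomial $\prod z_i^{k_i}$ of degree $M$ corresponds the diagonal entry $\sum k_i\rho_i$. Multiply the monomial by $u^r$, where the integer $r=O(M)$ is chosen so that the constant term of $\rho=r+\sum k_i\rho_i$ has real part in $[0,1)$.

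Let $E$ be the $\C$-span of the resulting basis of $\LL[\overline y]_M$. The transition matrices between this basis and the monomials in $\overline y$, in both directions, have entries of order at least $-c_1M$ in $t$. Further, $E=\bigoplus E_\rho$, where $\nabla$ acts on $E_\rho$ as $\rho$ plus a constant nilpotent map, and no two distinct $\rho$ differ by an integer.

Every $\nabla$-stable $\LL$-subspace $\mathcal U$ is spanned by $\mathcal U\cap E$. To see this, note that the differential modules $\LL E_\rho$ have no composition factors in common. We may thus suppose that $\mathcal U\subseteq\LL E_\rho$ and, after subtracting $\rho$ from $\nabla$, that $\rho=0$. The generalised eigenspaces of $\nabla$ on $E_0[[u]]/u^kE_0[[u]]$ are the spaces $u^iE_0$. So the constant term of an element of $\mathcal U\cap E_0[[u]]$ lies in $\mathcal U+u^kE_0[[u]]$ for every $k$, and hence in $\mathcal U$. These constant terms span $\mathcal U$ by Nakayama's lemma.

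Apply this to the stable subspaces $\LL\mathcal W$ and $\ker\pi$. We obtain a basis $\epsilon_1,\ldots,\epsilon_\mu$ of $E$ such that $\epsilon_1,\ldots,\epsilon_j$ span $\LL\mathcal W$, while $\ker\pi$ is spanned by some of the $\epsilon_i$ with $i>j'$. In this basis all the coordinates of $P_i$ have order at least $-c_1M$. The first $j'$ have order at least $N-c_1M$, because $P_i\in\ker\pi+t^N\K[[t]][\overline y]_M$. Therefore $P_1\wedge\ldots\wedge P_j$ equals $\epsilon_1\wedge\ldots\wedge\epsilon_j$ times a scalar of order at least $j'N-c_1Mj$. In the monomial basis, every $j\times j$ minor of $(P_1,\ldots,P_j)$ consequently has order at least $j'N-2c_1Mj$. One of these minors is a non-zero polynomial, of degree at most $\sum\deg_tP_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{generation}]
As in Shidlovskii's lemma, a gap in the degrees will give a differential submodule. The module $I_N$ is free of rank $\mu$, and its codimension over $\K$ in $\K[t][\overline y]_M$ is $\mu'N$. Choose a reduced basis $P_1,\ldots,P_\mu$, that is, one whose leading coefficients in $t$ are linearly independent. Its degrees $d_1\le\ldots\le d_\mu$ have sum $\mu'N$, and
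\begin{equation}\label{reduced}
\deg_t\sum a_iP_i=\max_i(\deg a_i+d_i)\qquad(a_i\in\K[t]).
\end{equation}
Let $j<\mu$ be the largest index with $d_{j+1}>d_j+b$, or $j=0$ if there is none. By \eqref{reduced}, the $\K(t)$-span $\mathcal W$ of $P_1,\ldots,P_j$ is stable under $\D$. Lemmas \ref{determinant} and \ref{hyperplane} give
$$
(\mu-j)d_{j+1}\le\mu'N-\sum_{i\le j}d_i\le(\mu'-j')N+O(M\mu)\le\frac mM(\mu-j)N+O(M\mu).
$$
Finally $d_\mu\le d_{j+1}+b\mu$.
\end{proof}

\section{Estimates and proof of Theorem \ref{linear}}\label{sec:estimates}

We may assume that $N$ is large. Put
$$
L=\log N,\qquad M=\left\lfloor L^{1/(m+2)}\right\rfloor,\qquad k=\lfloor N/M\rfloor,\qquad n=(m+2)k,
$$
so that $n+bk\le N/2$. Let $\mathcal K$ be the space of all $P\in I_N$ with $\deg_tP\le n$. We embed it in $\K^D$, $D=(n+1)\mu$, through the coordinates $\overline\xi$ defined by
$$
P=\sum_{a=0}^n\ \sum_{i_0+\ldots+i_m=M}\xi_{a,\overline\imath}\;\gamma_at^a\,y_0^{i_0}\cdots y_m^{i_m}.
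$$

\subsection{The equations}

The space $\mathcal K$ is defined by $R=\mu'N$ equations, one for each $\nu<N$ and each monomial of degree $M$ in $y_1,\ldots,y_m$. Divide the equations belonging to $t^\nu$ by $\gamma_\nu$, and write $f_l=\sum_r\gamma_ra_{l,r}t^r$. Each coefficient is then a sum of at most $(mN)^M$ terms
$$
\pm\frac{\gamma_a\gamma_{n_1}\cdots\gamma_{n_r}}{\gamma_\nu}\,a_{l_1,n_1}\cdots a_{l_r,n_r},\qquad r\le M,\quad a+n_1+\ldots+n_r=\nu.
$$
By Legendre's formula, $\gamma_\nu/(\gamma_a\gamma_{n_1}\cdots\gamma_{n_r})$ is an integer dividing $\lcm(1,\ldots,\lfloor sN\rfloor)^M$. So the conjugates and a common denominator of all the coefficients are $e^{O(MN)}$, and we can take
\begin{equation}\label{h1}
h_1=O(MN).
\end{equation}

\subsection{The linear forms}

Fix a positive integer $d$ with $d\alpha\in\Z_\K$, and define
$$
\phi_j(P)=d^N(\D^jP)(\alpha,\overline\lambda),\qquad 0\le j<k.
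$$
These forms have coefficients in $\Z_\K$. In any complex embedding, each application of $\D$ multiplies the sum of the moduli of the coefficients by $O(N)$. Also $\log\gamma_n=O(nL)$. Hence we can take
\begin{equation}\label{h2}
h_2=O(NL/M+MN).
\end{equation}

One of the elements $t^Ny_i^M$ of $I_N$ is non-zero at $(\alpha,\overline\lambda)$. So is, therefore, one element $P^*$ of the basis in Proposition \ref{generation}, and $\deg_tP^*\le(m+1)k$. The polynomials $(t-\alpha)^iP^*$, $0\le i<k$, lie in $\mathcal K$, and
$$
\phi_j\left((t-\alpha)^iP^*\right)=\begin{cases}0,&j<i,\\ d^N\,i!\,q(\alpha)^iP^*(\alpha,\overline\lambda)\ne0,&j=i.\end{cases}
$$
Thus $\phi_0,\ldots,\phi_{k-1}$ are linearly independent on $\mathcal K$.

\subsection{The remainders}

Let $\Delta$ be the product of the integers $\Delta_N$ which Lemma \ref{denominators} attaches to the $G$-functions $\sum_ra_{l,r}t^r$, $1\le l\le m$, and put $e_p=\ord_p\Delta$. Let $S'$ be the set of $p\in S$ with $p\nmid d$ and
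\begin{equation}\label{good}
8M(e_p+1)\le sN/p.
\end{equation}
Since $\log\Delta=O(N)$ and $\sum_{p\le N}\log p=O(N)$,
\begin{equation}\label{bad}
w(S\setminus S',N)\le O(1)+\frac{8M}{sN}\sum_{p\le N}(e_p+1)\log p=O(M).
\end{equation}

For each $p\in S'$ choose one $v|p$ with $|\Lambda_v|_v\le p^{-N/p}$. Let $\nu\ge N/2$. By \eqref{denbound} and \eqref{good}, the coefficient of $t^\nu$ in a product of at most $M$ of the series $f_l$ has order at least
$$
\frac{s\nu}p-M-\left(M+\frac\nu N\right)e_p\ge\frac{s\nu}p-\frac{sN}{8p}\left(1+\frac\nu N\right)\ge\frac{s\nu}{2p}
$$
at $v$. Now take $P\in\mathcal K$ and $j<k$, and put $Q=\D^jP$. Then $Q\in I_N$, $\deg_tQ\le N/2$, and the coefficients of $Q$ are bounded by $|\overline\xi|_v$. In $\pi(Q)$ only the powers $t^N,t^{N+1},\ldots$ occur, and their coefficients involve only coefficients of index $\nu\ge N/2$ of the above products. Evaluating at $t=\alpha$ and $y_i=\lambda_i$, we get
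$$
|Q(\alpha,\lambda_0-\Lambda_v,\lambda_1,\ldots,\lambda_m)|_v\le p^{-sN/(4p)}|\overline\xi|_v.
$$
This value differs from $Q(\alpha,\overline\lambda)$ by at most $|\Lambda_v|_v|\overline\xi|_v$. So Lemma \ref{principle} applies with $\eta_v=\min\{1,s/4\}\,N(\log p)/p$. Together with \eqref{h1}, \eqref{h2}, \eqref{bad} and $\mu'=O(M^{m-1})$, it gives
$$
w(S,N)\ll\frac LM+M^{m+1}\ll L^{1-\frac1{m+2}}.
$$
Theorem \ref{linear} is proved. \qed

\section{Lifting: proofs of Theorems \ref{lifting} and \ref{division}}

Let $\mathcal O$ be the ring of functions in $\K(t)$ without a pole at $\alpha$.

\begin{lemma}\label{module}
Let $\mathcal N\subset\Gs$ be a finitely generated $\K[t]$-module such that $\mathcal{ON}$ is closed under differentiation, and let $g\in\mathcal N$. If the set of primes $p$ with $g_v(\alpha)=0$ for some $v|p$ is not sparse, then $g\in(t-\alpha)\mathcal N$.
\end{lemma}

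\begin{proof}
The $\mathcal O$-module $\mathcal{ON}\cap\K(t)$ is finitely generated and closed under differentiation, so it is $\mathcal O$ or $0$. Accordingly $\mathcal N'=\mathcal{ON}+\mathcal O$ equals $\mathcal{ON}$ or $\mathcal{ON}\oplus\mathcal O$. In both cases $\mathcal N'$ has an $\mathcal O$-basis $1,g_1,\ldots,g_r$ with $g_i\in\mathcal N$, and this vector is regular at $\alpha$. Write $g=c_0+\sum c_ig_i$ with $c_i\in\mathcal O$. By Corollary \ref{convergence}, the equation
$$
c_0(\alpha)+\sum_{i=1}^rc_i(\alpha)g_{i,v}(\alpha)=0
$$
holds for some $v|p$, for a set of primes $p$ which is not sparse. Theorem \ref{linear} forces $c_i(\alpha)=0$ for all $i$; for $r=0$ this is trivial. Thus $g\in(t-\alpha)\mathcal N'\cap\mathcal{ON}=(t-\alpha)\mathcal{ON}$. The claim follows because $\mathcal N/(t-\alpha)\mathcal N\to\mathcal{ON}/(t-\alpha)\mathcal{ON}$ is an isomorphism.
\end{proof}

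\begin{proof}[Proof of Theorem \ref{lifting}]
Let $\mathcal N$ be generated by the monomials in $f_1,\ldots,f_m$ of degree at most $\deg Q$, or exactly $\deg Q$ if $Q$ is homogeneous. Lemma \ref{module} gives $Q(\overline f)=(t-\alpha)Q_1(t,\overline f)$, where $Q_1$ is a $\K[t]$-combination of the corresponding monomials. Take $\widetilde Q=Q-(t-\alpha)Q_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{division}]
Let $\Theta$ be the minimal operator of $f$, of order $r$.

(i)$\Rightarrow$(ii). For every $k$ there are $c_{k,i}\in\K(t)$ such that each solution $z$ of $\Theta$ satisfies $z^{(k)}=\sum_{i<r}c_{k,i}z^{(i)}$. Apply Cramer's rule to the basis of solutions in (A2). It shows that the poles of the $c_{k,i}$ at $\alpha$ have orders bounded by the order of vanishing of the Wronskian. Hence the derivatives of $f$ generate a finitely generated $\mathcal O$-module. Lemma \ref{module} therefore applies to $\mathcal N=\sum_{i\le k}\K[t]f^{(i)}$ for large $k$, and $f/(t-\alpha)\in\mathcal N\subset\Gs$.

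(ii)$\Rightarrow$(iii). As in \cite{Andre2}, apply (A2) to $f/(t-\alpha)$, whose minimal operator is $\Theta\circ(t-\alpha)$.

(iii)$\Rightarrow$(iv). If $f$ converges at $\alpha$ in $\K_v$, it converges on the disc $|t|_v\le|\alpha|_v$. Its Taylor expansion at $\alpha$ is a solution of $\Theta$ in $\K_v[[t-\alpha]]$, so it has no constant term.

(iv)$\Rightarrow$(i). This follows from Corollary \ref{convergence}.
\end{proof}

\section{Algebraic parameter: proof of Theorem \ref{parameter}}

The series $G(x,t)=\sum(x)_nt^n\in\Z[x][[t]]$ satisfies
\begin{equation}\label{equations}
t^2\frac{\partial G}{\partial t}=(1-xt)G-1,\qquad G(x-1,t)=1+(x-1)t\,G(x,t).
\end{equation}
If $\theta$ is a positive integer, then $G(\theta,t)$ is a divergent element of $\mathcal G_1$, and Theorem \ref{linear} with $m=1$ gives the result. We may thus assume that $\theta\notin\Z$. In this section we put
$$
\D=t^2\frac\partial{\partial t}+\big((1-xt)Y-1\big)\frac\partial{\partial Y},\qquad\sigma(x,t,Y)=\big(x-1,\,t,\,1+(x-1)tY\big),
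$$
and
$$
J_N=\left\{P\in\C[x,t,Y]\ \middle|\ P(x,t,G(x,t))\in t^N\C[x][[t]]\right\}.
$$
By \eqref{equations}, the ideal $J_N$ is stable under $P\mapsto\D P$ and $P\mapsto P\circ\sigma$. Moreover, if $(x-x_0)P$ or $(t-\alpha)P$ lies in $J_N$, then so does $P$. The role of Proposition \ref{generation} is taken by the following.

\begin{proposition}\label{generation2}
There is an absolute constant $c_2$ with the following property. Let $r\ge3$ and $N\ge r^5$ be integers, and let $\omega=(\theta',\alpha,\beta')\in\C^3$ with $\theta'\notin\Z$. Then there is an $E\in J_N$ with
$$
E(\omega)\ne0,\qquad\deg_YE\le3r^2,\qquad\deg_xE,\ \deg_tE\le c_2N/r.
$$
\end{proposition}

\subsection{Two lemmas}

\begin{lemma}\label{plane}
Fix $x=x_0\in\C\setminus\Z$. Let $Q\in\C[t,Y]$ be non-zero, with $\deg_tQ\le n$ and $\deg_YQ\le M$, where $1\le M\le n$. Then $Q,\D Q,\ldots,\D^{3n}Q$ have fewer than $3M$ common zeros with $t\ne0$.
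\end{lemma}

\begin{proof}
Write $Q=c\,t^{e_0}\prod_{i\geq1}Q_i^{e_i}$ with irreducible $Q_i$ prime to $t$. We first check that $Q_i\nmid\D Q_i$. This is clear if $Q_i\in\C[t]$. Otherwise, divisibility would make the roots $Y(t)$ of $Q_i$ solutions of $t^2Y'=(1-x_0t)Y-1$, and their mean would be a rational solution. A comparison of orders shows that such a solution has no pole in $\C$. But the only power series solution is $G(x_0,t)$, which is not a polynomial.

Through each point with $t\ne0$ passes a smooth integral curve of $\D$. Let $o_i$ be the order of $Q_i$ along it at that point. At a common zero as in the lemma we have $\sum_{i\ge1}e_io_i>3n$. Since $\sum_{i\ge1}e_i\le2n$, this gives
$$
\sum_{i\ge1}e_i\max\{o_i-1,0\}>n.
$$
The number $\max\{o_i-1,0\}$ is at most the local intersection multiplicity of $Q_i$ and $\D Q_i$. By B\'ezout's theorem on $\mathbb P^1\times\mathbb P^1$, these multiplicities add up to at most $(2n+1)\deg_YQ_i$. So the sum of the left side over all the points is at most $3nM$.
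\end{proof}

The second lemma is a classical property of the Bezoutian; compare \cite{SS}.

\begin{lemma}\label{bezoutian}
Let $\omega$ be an isolated common zero of $P_1,P_2,P_3\in\C[X_1,X_2,X_3]$. There is a polynomial $E$ with $E(\omega)=1$ such that, for each $j$, we have $\deg_{X_j}E\le\sum_i\deg_{X_j}P_i$ and $(X_j-\omega_j)^eE\in(P_1,P_2,P_3)$ for large $e$.
\end{lemma}

\begin{proof}
Using divided differences, write $P_i(X)-P_i(Z)=\sum_jP_{ij}(X,Z)(X_j-Z_j)$, and let $B=\det(P_{ij})$. Denote by $\operatorname{Res}\psi$ the local Grothendieck residue at $Z=\omega$ of $\psi\,dZ_1\,dZ_2\,dZ_3$ with respect to $P_1(Z),P_2(Z),P_3(Z)$; see \cite[Section 5.1]{GH}. Put $E(X)=\operatorname{Res}B(X,Z)$. The degree bounds are clear. Since $P_i(Z)=\sum_jP_{ij}(\omega,Z)(Z_j-\omega_j)$, the transformation law for residues gives $E(\omega)=1$.

By Cramer's rule, $(X_j-Z_j)B$ lies in the ideal generated by all the $P_i(X)$ and $P_i(Z)$. Hence so does
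$$
\big((X_j-\omega_j)^e-(Z_j-\omega_j)^e\big)B(X,Z).
$$
The residue annihilates the local ideal of the $P_i(Z)$ at $\omega$, which contains $(Z_j-\omega_j)^e$ for large $e$. Taking residues gives the last claim.
\end{proof}

\subsection{Proof of Proposition \ref{generation2}}

Put $M=r^2$ and $n_0=\lceil2N/r\rceil$, so that $M\le n_0\le N$. The polynomials of degree at most $n_0$ in each of $x$ and $t$, and at most $M$ in $Y$, form a space of dimension greater than $4N^2$. For $\nu<N$, the coefficient of $t^\nu$ in $P(x,t,G)$ has degree less than $2N$ in $x$. So membership in $J_N$ imposes at most $2N^2$ conditions, and there is a non-zero $P\in J_N$ with these degree bounds. After dividing out factors $x-x_0$, we may assume that $P(x_0,t,Y)\ne0$ for all $x_0\in\C$.

As is usual in zero estimates, we pass to derivatives and translates. The polynomials
\begin{equation}\label{family}
(\D^aP)\circ\sigma^b,\qquad0\le a\le3n_0,\quad0\le b<3M,
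\end{equation}
lie in $J_N$. Their degree is at most $M$ in $Y$, and at most $4n_0+3M^2=O(N/r)$ in each of $x$ and $t$. We claim that their common zero set contains no irreducible curve $C$ through $\omega$.

Suppose that it does. Then $t$ is not identically zero on $C$. Lemma \ref{plane} with $x_0=\theta'$ shows that $x$ is not constant on $C$. Let $C_b$ be the closure of $\sigma^b(C)$. All the $\D^aP$, $a\le3n_0$, vanish on $C_0,\ldots,C_{3M-1}$. If these curves were distinct, a general plane $x=x_0$ would meet them in at least $3M$ points with $t\ne0$, contrary to Lemma \ref{plane}. Since $\sigma$ is injective where $(x-1)t\ne0$, it follows that $C_b=C$ for some $b\ge1$.

Then $C$ contains the infinitely many points $\sigma^{ib}(\omega)$, so $t=\alpha$ on $C$. For general $x$, the map $\sigma$ sends the fibre of $C_0\cup\ldots\cup C_{b-1}$ over $x$ bijectively onto the fibre over $x-1$. The mean of $Y$ over the fibre is therefore a rational function $y(x)$ with
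$$
y(x-1)=1+\alpha(x-1)y(x).
$$
If $y$ had poles in $\C$, one of largest real part, say $x_0$, would give a pole at $x_0+1$ on the left side only. So $y$ is a polynomial. It is non-zero, and the two sides then have different degrees. This contradiction proves the claim.

If one of the polynomials \eqref{family} is non-zero at $\omega$, we take it as $E$. Otherwise $\omega$ is an isolated common zero of them, and hence of three general linear combinations $P_1,P_2,P_3$ of them. Lemma \ref{bezoutian} gives a polynomial $E$ of the required degrees with $E(\omega)=1$ and $(t-\alpha)^eE\in J_N$. Thus $E\in J_N$. \qed

\subsection{Product formula again}

From now on, constants depend on $\K$, $\theta$, $\alpha$ and $\beta$. For a large integer $N$ put
$$
L=\log N,\qquad r=\lfloor L^{1/9}\rfloor,\qquad k=\lfloor N/r^3\rfloor,\qquad n=\lceil(c_2+1)N/r\rceil.
$$
Let $\mathcal K$ be the space of those polynomials
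$$
P=\sum_{a,b=0}^n\ \sum_{l=0}^{3r^2}\xi_{a,b,l}\binom xa\,b!\,t^b\,Y^l,\qquad\xi_{a,b,l}\in\K,
$$
which lie in $J_N$. There are $D=O(N^2)$ coordinates. For $\nu<N$, the coefficient of $t^\nu$ in $P(x,t,G)$ is zero as soon as it vanishes at $x=1,\ldots,2N$. This gives $R=2N^2$ equations over $\Q$. After division by $\nu!$, the coefficient of $\xi_{a,b,l}$ is
$$
\binom xa\sum_{b+n_1+\ldots+n_l=\nu}\frac{b!\,n_1!\cdots n_l!}{\nu!}\prod_{i=1}^l\binom{x+n_i-1}{n_i}.
$$
Each binomial coefficient is an integer at most $2^{3N}$, and each denominator divides $\lcm(1,\ldots,N)^{3r^2}$. So we can take $h_1=O(r^2N)$.

Let $d$ be a common denominator of $\theta,\alpha,\beta$, and write
$$
\omega_i=\sigma^i(\theta,\alpha,\beta)=(\theta-i,\alpha,\beta_i),\qquad\phi_{ij}(P)=d^Nn!\,(\D^jP)(\omega_i)\qquad(0\le i,j<k).
$$
The number $\beta_i$ is a polynomial over $\Z$ in $\theta,\alpha,\beta$ of degree less than $2k$, and its conjugates are $e^{O(kL)}$. Since $2(n+k)+6r^2k\le N$, the forms $\phi_{ij}$ have coefficients in $\Z_\K$. As in Section \ref{sec:estimates}, we can take $h_2=O((n+r^2k)L)=O(NL/r)$.

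Let $E_i$ be the polynomial given by Proposition \ref{generation2} for the point $\omega_i$. The polynomials
$$
P_{ij}=E_i\cdot(t-\alpha)^j\prod_{0\le i'<k,\ i'\ne i}(x-\theta+i')
$$
lie in $\mathcal K\otimes_\K\C$. As $\D x=0$, we have $\phi_{i'j'}(P_{ij})=0$ if $i'\ne i$ or $j'<j$, whereas $\phi_{ij}(P_{ij})\ne0$. So the $k^2$ forms $\phi_{ij}$ are linearly independent on $\mathcal K$.

Remove from $S$ the finitely many primes which divide $d$, those above which $\alpha$ is not always a unit, and those modulo which the minimal polynomial of $\theta$ has a multiple root. For each remaining $p\le N$ choose $v|p$ as in the theorem. Convergence implies $|\theta+i|_v<1$ for some integer $i$, so $\theta\in\Z_p\subset\K_v$ by Hensel's lemma. It follows that
$$
\binom{\theta-i}a\in\Z_p,\qquad\ord_v(\theta-i)_\nu\ge\ord_p\nu!\ge\frac\nu p-1.
$$
Also $\beta_i=G_v(\theta-i,\alpha)$ by \eqref{equations}. For $P\in\mathcal K$, the polynomial $(\D^jP)(\theta-i,t,Y)$ has coefficients bounded by $|\overline\xi|_v$ and degree at most $N/2$ in $t$. It becomes divisible by $t^N$ when $Y=G(\theta-i,t)$. Its value at $(\alpha,\beta_i)$ thus involves only coefficients of index at least $N/2$ of the powers $G(\theta-i,t)^l$, $l\le3r^2$. Hence Lemma \ref{principle} applies with
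$$
\eta_v=\max\left\{0,\frac N{2p}-3r^2\right\}\log p.
$$
It yields
$$
Nw(S,N)\ll r^2N+\frac{NL}r+\frac{r^2N^3}{k^2}\ll N\left(\frac Lr+r^8\right)\ll NL^{8/9},
$$
and Theorem \ref{parameter} is proved. \qed

\section{Corollaries and examples}\label{sec:examples}

\subsection{Arithmetic progressions}

The primes in a reduced residue class modulo $n$ have $w(S,x)\sim(\log x)/\varphi(n)$, so they do not form a sparse set. Theorem \ref{lifting} therefore gives the following.

\begin{corollary}
Let $f_1,\ldots,f_m\in\Gs$ form a vector regular at $\alpha$. If a relation \eqref{relation} holds for one valuation above each sufficiently large prime of a single reduced residue class, then it comes from a functional relation. If the $f_i$ are algebraically independent over $\K(t)$, then a relation \eqref{relation} with $Q\neq0$ holds only above a sparse set of primes.
\end{corollary}

\subsection{Powers of factorials}

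\begin{example}
Let $k\ge1$ and $\delta=t\frac d{dt}$. The series $f=\sum n!^kt^n$ lies in $\mathcal G_k$ and satisfies $f-1=t(\delta+1)^kf$. So $(1,f,\delta f,\ldots,\delta^{k-1}f)^T$ is regular at every $\alpha\ne0$. A linear relation over $\K[t]$ between its entries would give, on comparing coefficients, an identity
$$
\sum_{j=0}^J\frac{Q_j(n)}{\big(n(n-1)\cdots(n-j+1)\big)^k}=0,\qquad\deg Q_j<k,\quad Q_J\ne0.
$$
This is absurd for $J=0$, and for $J\ge1$ only the last term has a pole at $n=J-1$. Hence Theorem \ref{linear} applies. For a non-zero $Q\in\Q[x]$ of degree less than $k$ and any $\beta\in\Q$, we obtain
$$
\sum_{n=0}^\infty Q(n)\,n!^k\ne\beta\quad\text{in }\Q_p
$$
for all $p$ outside a sparse set. The bound on the degree cannot be relaxed, since $\sum_{n=0}^\infty((n+1)^k-1)\,n!^k=-1$ in every $\Q_p$.
\end{example}

\subsection{A cubic parameter}

\begin{example}
For an odd prime $p\equiv2\pmod3$, let $\theta_p$ be the unique cube root of $2$ in $\Z_p$, and put $g_p=\sum_{n=0}^\infty(\theta_p)_n\in\Z_p$. Let $Q\in\Z[Y]$ be non-zero. Apply Theorem \ref{parameter} over a field containing $\sqrt[3]2$ and the roots of $Q$, taking each root in turn as $\beta$. It follows that the primes with $Q(g_p)=0$ form a sparse set, and in particular that the sum of their reciprocals converges.
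\end{example}

\end{document}
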